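\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\def\ra{\rightarrow}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}

\title{A Deterministic Polynomial-time Approximation Scheme for Counting Solutions of Polynomial Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Given an integer polynomial $p$ of degree $d$ in $n$ variables and a
capacity $C$, we consider the problem of counting the points of
$\{0,1\}^n$ with $p(x)\leq C$. The case $d=1$ is the knapsack counting
problem. For every fixed $d$, we give a deterministic algorithm that
finds the fraction of such points to within $\pm\eps$ in time
polynomial in the input length and in $1/\eps$. For $d\geq 2$, relative
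approximation is NP-hard, and the known deterministic algorithms take
superpolynomial time when $\eps=1/n$. The algorithm is a dynamic
program that maintains a short list of partial assignments. Deciding
which of them to keep turns out to be a counting problem of degree
$d-1$. The same method estimates, in polynomial time, the acceptance
probability of any oblivious branching program that reads each
variable a bounded number of times. It also approximates the number of
solutions of $k$ knapsack constraints to relative error $\eps$ in time
$n^{O(k)}\eps^{-O(1)}$, improving the exponent from $O(k^2)$.
\end{abstract}

\section{Introduction}

The simplest use of randomness in computation is to estimate the
fraction of inputs on which a function equals $1$. About $\eps^{-2}$
random trials give the answer to within $\pm\eps$. The standard
hardness assumptions that imply P=BPP also imply that a deterministic
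algorithm can do this in polynomial time for every Boolean circuit
(see \cite{AB}). Unconditionally, such algorithms are known for few
classes of functions, especially if the time must be polynomial in
$1/\eps$.

Linear inequalities are one such class. Counting the $0/1$ solutions of
a linear inequality is the \#P-complete knapsack counting problem.
After the randomized schemes of Morris and Sinclair \cite{MS} and Dyer
\cite{Dyer}, deterministic fully polynomial schemes were found by
\v{S}tefankovi\v{c}, Vempala and Vigoda \cite{SVV} and by Gopalan,
Klivans and Meka \cite{GKM}. Their running time has since been improved
\cite{GMW,JPS}.

In this paper the inequality is $p(x)\leq C$, where $p$ is a polynomial
of degree $d$. The indicator of such an inequality is called a
polynomial threshold function. Examples of the resulting counting
problem are to count the cuts of a graph that exceed a given weight, or
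the assignments that satisfy at least a given number of clauses of a
$d$-CNF formula. Already for $d=2$ it is NP-hard to decide whether
there is any solution. So the goal is to match random sampling, that
is, to find the fraction of solutions to within $\pm\eps$.

This problem has been studied at length. For fixed $d$, the
pseudorandom generator of Meka and Zuckerman \cite{MZ} solves it in
time $n^{(1/\eps)^{O(d)}}$. De, Diakonikolas and Servedio \cite{DDS}
obtained time $\mathrm{poly}(n)\,2^{\mathrm{poly}(1/\eps)}$ for $d=2$.
De and Servedio \cite{DS} obtained time $f(d,\eps)\,n^{O(d)}$ for all
$d$, where $f$ grows very quickly. These works rest on invariance
principles or central limit theorems, and their bounds are no better
than exhaustive search when $\eps=1/n$. For that accuracy, the best
bound we know of is $\exp(2^{O(\sqrt{\log n})})$, even for $d=2$. It
follows from a generator of Servedio and Tan \cite{ST}.

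The obstacle to dynamic programming is easy to describe. When some
variables of a linear form are fixed, all that has to be remembered is
a partial sum. Partial sums are totally ordered, so they can be grouped
into a few classes. When some variables of a quadratic polynomial are
fixed, one has to remember a linear form in the other variables. There
are exponentially many such forms, and typically no two of them behave
alike.

We therefore do not group partial assignments. We keep a short list of
them whose {\em average} behaves like the average of all of them. To
each partial assignment $a$ we attach a vector in a Hilbert space that
encodes the function $y\mapsto p(a,y)$ of the remaining variables. An
average of vectors can be approximated greedily by an average of a few
of them, provided that their inner products are known. We choose the
encoding so that the inner product for $a$ and $a'$ depends only on the
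distribution of
\[
p(a,y)-p(a',y).
\]
The terms of degree $d$ in $y$ cancel in this difference. Hence the
inner products can be estimated by a recursive call of degree $d-1$.

The ingredients have precedents. The greedy step is the deterministic
form of Maurey's sampling argument \cite{Pisier,Jones,Barron}, also
known as kernel herding \cite{CWS}. Yin and Zhang \cite{YZ} recently
used it for deterministic counting in spin systems, with inner products
computed by dynamic programming. Lowering the degree by the
Cauchy--Schwarz inequality goes back to Weyl. It underlies the
multiparty communication bounds of Babai, Nisan and Szegedy \cite{BNS}
and the generators for polynomials over small finite fields
\cite{BV,Lovett,Viola}. Our encoding uses the dyadic decomposition of
boxes that is standard in discrepancy theory. The new step is to obtain
the inner products from a simpler instance of the counting problem
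itself.

We prove the following.

\begin{theorem}\label{thm:main}
Let $p$ be an integer polynomial of degree at most $d$ in $n$
variables, let $C$ be an integer, and let $L\geq n$ be the length of
this input. Let $Z$ be the number of $x\in\{0,1\}^n$ with $p(x)\leq C$.
There is a deterministic algorithm which, given $\eps\in(0,1)$, outputs
$Z'$ with $|Z'-Z|\leq\eps 2^n$ in time $(L/\eps)^{O(2^d)}$. If
$Z>\eps2^n$, it also outputs a solution.
\end{theorem}

For fixed $d$, the running time is also polynomial for any fixed number
of inequalities, together with arbitrarily many polynomial equations
and congruences (Theorem~\ref{thm:general}). The algorithm uses the
coefficients of $p$, so it does not give a pseudorandom generator. For
constant $\eps$, the algorithm of \cite{DS} has a better dependence on
$d$ in the exponent of $n$.

The method is not tied to polynomials. A branching program is
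{\em oblivious read-$r$} if the order in which it reads the variables
does not depend on the input, and each variable is read at most $r$
times. Such programs model small-space algorithms that may return to
their random bits. For $r=1$ the acceptance probability is a matrix
product. For $r\geq2$ the best deterministic algorithms we know of come
from pseudorandom generators \cite{IMZ,GV}, and take time
$\exp(n^{\Omega(1)})$.

\begin{theorem}\label{thm:read}
The acceptance probability of an oblivious read-$r$ branching program
of width $W$ on $n\geq 2$ variables can be computed deterministically
to within $\pm\eps$ in time $(n/\eps)^{O(2^r)}\,W^{O(r2^r)}$.
\end{theorem}

Finally, we return to the knapsack problem, now with $k$ constraints.
Dyer \cite{Dyer} gave a randomized scheme with running time
$n^{O(k)}\eps^{-2}$. The deterministic scheme of \cite{GKM} takes time
$n^{O(k^2)}$ for fixed $\eps$, as does its recent extension
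\cite{Gunluk}. We close this gap up to a constant factor in the
exponent.

\begin{theorem}\label{thm:knap}
Let $Z$ be the number of $x\in\{0,1\}^n$ with
$\sum_i w_{ji}x_i\leq C_j$ for $j=1,\dots,k$, where the weights and
capacities are nonnegative integers of total length $L$. There is a
deterministic algorithm which outputs $Z'$ with $|Z'-Z|\leq\eps Z$ in
time $n^{O(k)}(L/\eps)^{O(1)}$.
\end{theorem}

\section{Algorithm}
\label{sec:algorithm}

We describe the algorithm in a setting general enough to give both
Theorem~\ref{thm:main} and Theorem~\ref{thm:knap}. Throughout, we
assume that the input has $n\geq2$ variables.

Let $\Gamma=\Z^k\times H$, where $k\geq0$ and $H$ is a product of
finitely many cyclic groups, finite or infinite. A
{\em polynomial map of degree at most $d$} is a function
\[
p(x)=\sum_{S\subseteq[n],\ |S|\leq d}c_S\prod_{i\in S}x_i,
\qquad c_S\in\Gamma,\quad x\in\{0,1\}^n.
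\]
A {\em box} is a set $I_1\times\dots\times I_k\times\{h\}$, where the
$I_j$ are intervals of integers, possibly unbounded, and $h\in H$. Thus
the condition $p(x)\in B$, for a box $B$, consists of $k$ two-sided
inequalities and any number of equations and congruences. Let
$\lambda\geq d+2$ be an integer such that
\begin{equation}\label{range}
|p_j(x)|\leq 2^{\lambda-d-2}\qquad
\mbox{for all $x$ and for $j=1,\dots,k$.}
\end{equation}

As in \cite{GKM}, we allow $x$ to come from a small-space source. A
{\em source of width $W$} is a Markov chain with states
$s_0,\dots,s_n\in[W]$, where $s_0$ is fixed. Given $s_{t-1}$, the pair
$(x_t,s_t)\in\{0,1\}\times[W]$ is drawn from an explicitly given
rational distribution $P_t(\cdot,\cdot\mid s_{t-1})$. We write $\mu$
for the law of $x$ and let $\alpha_t(s)=\Pr[s_t=s]$. We write
$\mu_{t,s}$ for the law of $(x_{t+1},\dots,x_n)$ when the chain is
started in state $s$ at time $t$. This is again a source of width $W$.
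The uniform distribution is a source of width $1$.

A distribution $\nu$ on $\{0,1\}^n$ is an {\em $\eps$-sample} for
$(\mu,p)$ if
\[
\big|\Pr_{x\sim\nu}[p(x)\in B]-\Pr_{x\sim\mu}[p(x)\in B]\big|\leq\eps
\qquad\mbox{for every box $B$.}
\]

\begin{theorem}\label{thm:general}
Let $\mu$ be a source of width $W$, let $p$ be a polynomial map of
degree at most $d$ satisfying \eqref{range}, and let $L$ be the total
length of their descriptions. An $\eps$-sample for $(\mu,p)$, given as
a list of strings with their probabilities, can be computed
deterministically in time
\[
(n\lambda^k/\eps)^{O(2^d)}\,W^{O(d)}\,L^{O(1)}.
\]
\end{theorem}

Theorem~\ref{thm:main} is the case $k=W=1$ with $H$ trivial, where we
can take $\lambda=L+d+2$. We output
$Z'=2^n\Pr_{x\sim\nu}[p(x)\leq C]$. If $Z>\eps2^n$ then $Z'>0$, so one
of the listed strings is a solution.

We need two lemmas. The first replaces an average of vectors by an
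average of $N$ of them. It uses only estimates of their inner products.

\begin{lemma}\label{lem:compress}
Let $\pi$ be a rational probability distribution on a finite set $J$.
Let $v_a$, $a\in J$, be vectors in a real Hilbert space with
$\|v_a\|^2\leq\Lambda$, and let $N\geq1$ be an integer. Suppose that we
are given rational numbers $G[a,a']$ with
\[
\big|G[a,a']-\langle v_a,v_{a'}\rangle\big|\leq\Lambda/N
\qquad\mbox{for all $a,a'\in J$.}
\]
From $\pi$ and $G$ we can compute, in time polynomial in $N$ and their
length, a list $a_1,\dots,a_N\in J$ such that
\[
\Big\|\frac1N\sum_{i=1}^N v_{a_i}-\sum_{a\in J}\pi(a)v_a\Big\|
\leq 3\sqrt{\Lambda/N}.
\]
\end{lemma}

The second lemma provides the encoding. For $u=(u_1,\dots,u_k,h)\in
\Gamma$, define
\begin{equation}\label{kernel}
\kappa(u):=\mathbf 1[h=0]\,\prod_{j=1}^k\ \sum_{e=0}^{\lambda-1}
\max\big\{0,\,1-2^{-e}|u_j|\big\}.
\end{equation}

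\begin{lemma}\label{lem:embed}
There is a map $\phi$ from $\Gamma$ to a real Hilbert space with the
following properties.
\begin{enumerate}
\item[(a)] $\langle\phi(u),\phi(u')\rangle=\kappa(u-u')$. In
particular, $\|\phi(u)\|^2=\lambda^k$.
\item[(b)] The function $\kappa$ is a nonnegative combination of
indicators of boxes, with coefficients that sum to $\lambda^k$.
\item[(c)] Let $B$ be a box in which each interval $I_j$ has at most
$2^\lambda$ elements. There is a vector $\psi_B$ with
$\|\psi_B\|^2\leq(2\lambda)^k$ such that
$\langle\psi_B,\phi(u)\rangle=\mathbf 1[u\in B]$ for all $u\in\Gamma$.
\end{enumerate}
\end{lemma}

Both lemmas are proved in Section~\ref{sec:proofs}. The algorithm never
constructs $\phi$. It only evaluates $\kappa$.

The algorithm fills in a table $A$. For each time $t$ and each state
$s$ with $\alpha_t(s)>0$, the entry $A[t,s]$ is a list of $N$ strings
in $\{0,1\}^t$, with repetitions allowed. It stands in for the
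conditional law of $(x_1,\dots,x_t)$ given $s_t=s$.

Given row $t-1$ of the table, consider the following experiment. Draw
$s'\sim\alpha_{t-1}$, draw $a'$ uniformly from $A[t-1,s']$, and draw
$(b,s)\sim P_t(\cdot,\cdot\mid s')$. The state $s$ then has law
$\alpha_t$. Let $\pi_{t,s}$ be the conditional law of the string $a'b$
given $s$. It is supported on at most $2WN$ strings, and it can be
computed exactly. The algorithm shortens it to a list of $N$ strings.

\begin{center}
\fbox{\begin{minipage}{4.7in}
{\bf BuildSample}$(\mu,p,d,\eps)$

\begin{enumerate}
\item If $d=0$ or there are no variables, output the point mass at the
all-zero string.
\item Set $N=\lceil 9n^2(2\lambda^2)^k/\eps^2\rceil$. Let $A[0,s_0]$
consist of $N$ copies of the empty string.
\item For $t=1\ra n$, and for each $s$ with $\alpha_t(s)>0$:
\begin{enumerate}
\item Compute $\pi_{t,s}$.
\item For all $a,a'$ in the support of $\pi_{t,s}$, set
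\begin{align*}
q(y)&=p(a,y)-p(a',y),\\
\nu'&=\mbox{\bf BuildSample}(\mu_{t,s},\,q,\,d-1,\,1/N),\\
G[a,a']&=\E_{y\sim\nu'}\,\kappa(q(y)).
\end{align*}
\item Let $A[t,s]$ be the list that Lemma~\ref{lem:compress} computes
from $\pi_{t,s}$ and $G$.
\end{enumerate}
\item Output the law of a uniform element of $A[n,s]$, where
$s\sim\alpha_n$.
\end{enumerate}
\end{minipage}}
\end{center}

In a recursive call, $n$ is the number of variables of that call, and
$\lambda$ is unchanged.

We now prove by induction on $d$ that the output is an $\eps$-sample.
If the algorithm stops in step 1, then $p$ is constant and there is
nothing to prove. So let $d\geq1$.

First we check that the recursive calls are valid. A monomial of $p$
that contains none of $x_1,\dots,x_t$ contributes equally to $p(a,y)$
and to $p(a',y)$. Every other monomial contains at most $d-1$ of the
remaining variables. Hence $q$ has degree at most $d-1$. Also
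$|q_j(y)|\leq2^{\lambda-(d-1)-2}$, so \eqref{range} holds for $q$ with
$d-1$ in place of $d$. By induction, $\nu'$ is a $(1/N)$-sample for
$(\mu_{t,s},q)$.

Fix $t$ and $s$. For $a\in\{0,1\}^t$, let $v_a$ be the function
$y\mapsto\phi(p(a,y))$. We regard it as a vector in the space of
Hilbert-space-valued functions of $y$ with inner product
$\langle f,g\rangle=\E_{y\sim\mu_{t,s}}\langle f(y),g(y)\rangle$. By
Lemma~\ref{lem:embed}(a), we have $\|v_a\|^2=\lambda^k$ and
\[
\langle v_a,v_{a'}\rangle
=\E_{y\sim\mu_{t,s}}\,\kappa\big(p(a,y)-p(a',y)\big).
\]
By Lemma~\ref{lem:embed}(b), replacing $\mu_{t,s}$ by the sample $\nu'$
changes this expectation by at most $\lambda^k/N$. Thus
Lemma~\ref{lem:compress} applies with $\Lambda=\lambda^k$. Writing
$a\sim A[t,s]$ for a uniform element of the list, we get
\begin{equation}\label{step}
\|\Delta_{t,s}\|\leq3\sqrt{\lambda^k/N},\qquad\mbox{where}\quad
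\Delta_{t,s}:=\E_{a\sim A[t,s]}\,v_a-\E_{a\sim\pi_{t,s}}\,v_a .
\end{equation}

Let $\nu_t$ be the law of the string $(a,y)$ obtained by drawing
$s\sim\alpha_t$, and then independently $a\sim A[t,s]$ and
$y\sim\mu_{t,s}$. Then $\nu_0=\mu$, and $\nu_n$ is the output. By the
Markov property, $\nu_{t-1}$ has the same description as $\nu_t$ with
$\pi_{t,s}$ in place of $A[t,s]$.

Let $B$ be a box. By \eqref{range}, we may intersect each of its
intervals with $[-2^{\lambda-2},2^{\lambda-2}]$ without changing the
event $p(x)\in B$. Then Lemma~\ref{lem:embed}(c) applies, and
\[
\Pr_{\nu_t}[p\in B]-\Pr_{\nu_{t-1}}[p\in B]
=\sum_s\alpha_t(s)\;\E_{y\sim\mu_{t,s}}
\langle\psi_B,\Delta_{t,s}(y)\rangle .
\]
By the Cauchy--Schwarz inequality and \eqref{step}, the right-hand side
has absolute value at most
\[
(2\lambda)^{k/2}\cdot3\sqrt{\lambda^k/N}\leq\eps/n .
\]
Summing over $t=1,\dots,n$ shows that $\nu_n$ is an $\eps$-sample. This
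completes the induction.

\subsection{Running Time}

Let $R=10n^2(2\lambda^2)^k$, where $n$ is the number of variables of
the original input. For $1\leq i\leq d$, let $N_i$ be the largest value
of $N$ used at depth $i$ of the recursion, where the first call has
depth $1$. Then $N_1\leq R/\eps^2$ and $N_{i+1}\leq RN_i^2$. By
induction,
\[
RN_i\leq(R/\eps)^{2^i}.
\]
A call at depth $i$ makes at most $nW(2WN_i)^2\leq W^3(RN_i)^2$
recursive calls. So the total number of calls is at most
\[
(d+1)\prod_{i=1}^dW^3(R/\eps)^{2^{i+1}}
\leq(d+1)\,W^{3d}\,(R/\eps)^{2^{d+2}} .
\]

It remains to bound the work within a call. The map $q$ has no more
monomials than $p$, and each of its coefficients is a signed sum of
coefficients of $p$, each used at most once. So every polynomial map
that arises has length $L^{O(1)}$. Every source that arises is a suffix
of the original one, so the numbers $\alpha_t(s)$ have length
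$L^{O(1)}$. A call outputs at most $WN$ strings, with probabilities
that are sums of numbers $\alpha_n(s)/N$. The function $\kappa$ is
evaluated by \eqref{kernel}. Hence, in exact rational arithmetic, each
call takes time polynomial in $L$, $W$ and $(R/\eps)^{2^d}$, apart from
its recursive calls. Since $R\leq(n\lambda^k)^{O(1)}$,
Theorem~\ref{thm:general} follows.

\section{Relative Error}
\label{sec:relative}

An additive estimate gives a relative one whenever the answer is known
not to be too small. For the knapsack problem, Dyer's rounding
\cite{Dyer} provides a source under which the solutions are not too
rare. It was used in this way in \cite{GKM}.

\begin{proof}[Proof of Theorem \ref{thm:knap}]
Replacing $w_{ji}$ by $2w_{ji}$ and $C_j$ by $2C_j+1$, we may assume
that $C_j>0$. Let $\Omega$ be the set of solutions. Let $\Omega'$ be
the set of $x\in\{0,1\}^n$ with
\[
\sum_i\lfloor n^2w_{ji}/C_j\rfloor\,x_i\leq n^2
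\qquad\mbox{for $j=1,\dots,k$.}
\]
Clearly $\Omega\subseteq\Omega'$. Every $x\in\Omega'$ satisfies
$\sum_iw_{ji}x_i\leq C_j+C_j/n$. If it violates constraint $j$, then it
contains an item with $w_{ji}>C_j/n$, and removing that item repairs
the constraint. So every element of $\Omega'$ is a solution together
with at most $k$ further items, and
\begin{equation}\label{dyer}
|\Omega'|\leq(n+1)^kZ .
\end{equation}

The uniform distribution $\mu$ on $\Omega'$ is a source of width
$(n^2+1)^k$. Its state is the vector of rounded partial sums. Its
transition probabilities are ratios of numbers of completions. These
numbers, and $|\Omega'|$ itself, are computed by the usual dynamic
program in time $n^{O(k)}$.

Frank and Tardos \cite{FT} showed that an integer vector of dimension
$n+1$ can be replaced, in polynomial time, by an integer vector with
entries of $O(n^3)$ bits, while preserving the sign of its inner
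product with every vector in $\{-1,0,1\}^{n+1}$. We apply this to each
constraint. We obtain a map $p:\{0,1\}^n\ra\Z^k$ of degree $1$, with
$\lambda=O(n^3)$, and a box $B$ such that $\Omega=\{x:p(x)\in B\}$.

By Theorem~\ref{thm:general}, we can compute an
$\eps(n+1)^{-k}$-sample $\nu$ for $(\mu,p)$ in time
$n^{O(k)}(L/\eps)^{O(1)}$. We output $Z'=|\Omega'|\Pr_\nu[p\in B]$. By
\eqref{dyer}, $|Z'-Z|\leq\eps(n+1)^{-k}|\Omega'|\leq\eps Z$.
\end{proof}

A second example concerns absolute moments. De and Servedio \cite{DS}
derived the following statement, with their dependence on $\eps$, from
their counting algorithm. It now holds with a fully polynomial running
time.

\begin{corollary}
Fix integers $d,m\geq1$. For an integer polynomial $p$ of degree at
most $d$ and a uniform $x\in\{0,1\}^n$, the moment $\E|p(x)|^m$ can be
computed deterministically to relative error $\eps$ in time polynomial
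in the input length and in $1/\eps$.
\end{corollary}

\begin{proof}
We can compute $\sigma^2=\E\,p^2$ exactly, and we may assume that
$\sigma>0$. Hypercontractivity \cite[Chapter 9]{OD} gives
$\E|p|^m\geq c_1\sigma^m$ and $\E|p|^{2m}\leq c_2\sigma^{2m}$, where
$c_1=3^{-dm}$ and $c_2=(2m-1)^{dm}$. Choose a rational $M$ between
$2c_2\sigma^m/(c_1\eps)$ and twice that number, and let
$f=\min\{|p|^m,M\}$. Then
\[
0\leq\E|p|^m-\E f\leq\E|p|^{2m}/M\leq\eps c_1\sigma^m/2 .
\]
We have $f=\int_0^M\mathbf 1[\,|p|^m>u\,]\,du$, and each event in this
integral says that $p$ lies outside an interval. Hence an
$\eps'$-sample gives $\E f$ to within $M\eps'$. For
$\eps'=c_1^2\eps^2/(8c_2)$ this is at most $\eps c_1\sigma^m/2$. The
total error is at most $\eps\,\E|p|^m$.
\end{proof}

\section{Branching Programs}
\label{sec:read}

An oblivious branching program of width $W$ has state set $[W]$, a
start state, a set of accepting states, and a sequence of steps. Step
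$t$ reads a variable $x_{i_t}$ and updates the state by a given map
$[W]\times\{0,1\}\ra[W]$. The program is read-$r$ if each index occurs
at most $r$ times in $i_1,i_2,\dots$. If some variables are fixed to
constants, the steps that read them can be merged into neighboring
steps.

The number of reads will play the role of the degree. The key choice is
to fix each variable at the moment when it is read for the {\em last}
time.

\begin{proof}[Proof of Theorem \ref{thm:read}]
We use recursion on $r$. Discard the variables that are never read. If
none remain, which is always the case for $r=0$, we simply run the
program.

Otherwise, number the variables in the order of their last reads, and
let $t_j$ be the step of the last read of $x_j$. Let
$N=\lceil9n^2W/\eps^2\rceil$. We construct lists $A_0,\dots,A_n$, where
$A_j$ consists of $N$ assignments to $x_1,\dots,x_j$. The list $A_0$
consists of $N$ copies of the empty assignment. Let $z_j$ be the
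acceptance probability when $(x_1,\dots,x_j)$ is drawn uniformly from
$A_j$ and the other variables are uniform. Then $z_0$ is the quantity
to be estimated. We output $z_n$, which is computed by running the
program on $N$ inputs.

Suppose that $A_{j-1}$ is known. Let $\pi$ be the law of a uniform
element of $A_{j-1}$ extended by a uniform bit. Write
$y=(x_{j+1},\dots,x_n)$. For $a\in\{0,1\}^j$, let $v_a(y)\in\R^W$ be
the indicator vector of the state after step $t_j$ on input $(a,y)$.
With the inner product $\E_y\langle\cdot,\cdot\rangle$ for uniform $y$,
we have $\|v_a\|=1$.

The steps after $t_j$ read only variables in $y$. Let
$g(y)\in\{0,1\}^W$ be the indicator vector of the states from which
these steps lead to acceptance. This vector does not depend on $a$, and
$\|g\|^2\leq W$. The program accepts $(a,y)$ exactly when
$\langle g(y),v_a(y)\rangle=1$. Therefore
\begin{equation}\label{hybrid}
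z_j-z_{j-1}=\big\langle g,\ \E_{a\sim A_j}v_a-\E_{a\sim\pi}v_a\big\rangle .
\end{equation}

The inner product $\langle v_a,v_{a'}\rangle$ is the probability that
the runs on $(a,y)$ and $(a',y)$ are in the same state after step
$t_j$. Both runs read the same variable at each step. So this is the
acceptance probability of an oblivious program of width $W^2$ on the
variables $y$, which performs the first $t_j$ steps of the two runs in
parallel. Every variable in $y$ has its last read after step $t_j$.
Hence the new program is read-$(r-1)$.

We estimate all these inner products to within $1/N$ by recursive
calls. We then let $A_j$ be the list given by Lemma~\ref{lem:compress}
with $\Lambda=1$. By \eqref{hybrid},
\[
|z_j-z_{j-1}|\leq3\sqrt{W/N}\leq\eps/n ,
\]
and so $|z_n-z_0|\leq\eps$.

For the running time, let $R=10n^2$, and let $N_i$ be the largest list
length at depth $i$, where the first call has depth $1$. The width at
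depth $i$ is $W^{2^{i-1}}$. Thus $N_1\leq RW/\eps^2$ and
$N_{i+1}\leq RW^{2^i}N_i^2$. By induction,
\[
RN_i\leq(R/\eps)^{2^i}\,W^{i2^{i-1}} .
\]
A call at depth $i$ makes at most $n(2N_i)^2\leq(RN_i)^2$ recursive
calls. Its remaining work is polynomial in $r$, $n$, $W^{2^i}$ and the
list lengths. Multiplying over $i=1,\dots,r$ gives the stated bound.
\end{proof}

\begin{corollary}
Fix $r$. Consider a Boolean formula of any depth, with arbitrary gates
of fan-in two, in which each variable occurs at most $r$ times. The
fraction of assignments that satisfy it can be computed
deterministically to within $\pm\eps$ in time polynomial in $n/\eps$.
\end{corollary}

\begin{proof}
Let the formula have $\ell\leq rn$ leaves. Evaluate it recursively,
always starting with the larger subformula. This reads the leaves once
each, in a fixed order, and stores at most $1+\log_2\ell$ bits. So it
is an oblivious read-$r$ program of width at most $2\ell$, and
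Theorem~\ref{thm:read} applies.
\end{proof}

\section{Proofs of Lemmas}
\label{sec:proofs}

It remains to prove the two lemmas stated in
Section~\ref{sec:algorithm}. We start with the greedy selection.

\begin{proof}[Proof of Lemma \ref{lem:compress}]
For $c\in\R^J$, define the quadratic forms
\[
F(c)=\Big\|\sum_ac_av_a\Big\|^2,\qquad
\tilde F(c)=\sum_{a,a'}c_ac_{a'}G[a,a'] .
\]
By the assumption on $G$,
\begin{equation}\label{forms}
|F(c)-\tilde F(c)|\leq\|c\|_1^2\,\Lambda/N .
\end{equation}
Let $\xi_a\in\R^J$ be the point mass at $a$ minus $\pi$. Then
$\|\xi_a\|_1\leq2$ and $\E_{a\sim\pi}\xi_a=0$. Moreover,
\[
\E_{a\sim\pi}F(\xi_a)=\E_{a\sim\pi}\|v_a\|^2-\|\E_{a\sim\pi}v_a\|^2
\leq\Lambda .
\]
By \eqref{forms}, $\E_{a\sim\pi}\tilde F(\xi_a)\leq5\Lambda$.

Set $c^{(0)}=0$. For $i=1,\dots,N$, choose $a_i\in J$ to minimize
$\tilde F(c^{(i-1)}+\xi_{a_i})$, and set
$c^{(i)}=c^{(i-1)}+\xi_{a_i}$. This takes polynomial time. The minimum
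is at most the average over $a\sim\pi$. In that average, the terms
linear in $\xi_a$ vanish. Hence
\[
\tilde F(c^{(i)})\leq\tilde F(c^{(i-1)})+\E_{a\sim\pi}\tilde F(\xi_a)
\leq\tilde F(c^{(i-1)})+5\Lambda .
\]
The vector $c=c^{(N)}/N$ therefore satisfies
$\tilde F(c)\leq5\Lambda/N$. Since $\|c\|_1\leq2$, \eqref{forms} gives
$F(c)\leq9\Lambda/N$, which is the required inequality.
\end{proof}

Next we construct the encoding.

\begin{proof}[Proof of Lemma \ref{lem:embed}]
Let $\mathcal E=\{0,\dots,\lambda-1\}^k$. For $e\in\mathcal E$, let
\[
Q_e=\prod_{j=1}^k\{0,\dots,2^{e_j}-1\}\times\{0\}\subseteq\Gamma .
\]
The Hilbert space is $\ell_2(\mathcal E\times\Gamma)$, and we define
\[
\phi(u)(e,z)=|Q_e|^{-1/2}\,\mathbf 1[u\in z+Q_e].
\]

We have $u'\in z+Q_e$ exactly when $z=u'-v$ for some $v\in Q_e$. Hence
\begin{equation}\label{mixture}
\langle\phi(u),\phi(u')\rangle=\sum_{e\in\mathcal E}\frac1{|Q_e|}
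\sum_{v\in Q_e}\mathbf 1[u-u'\in Q_e-v].
\end{equation}
The inner sum is zero unless $u$ and $u'$ have the same $H$-coordinate.
In that case it equals $\prod_j\max\{0,2^{e_j}-|u_j-u'_j|\}$. So
\eqref{mixture} equals $\kappa(u-u')$, which proves (a). Each set
$Q_e-v$ is a box, and the coefficients in \eqref{mixture} sum to
$|\mathcal E|=\lambda^k$. This proves (b).

For (c), let $B=I_1\times\dots\times I_k\times\{h\}$. Choose $\theta$
uniformly from $\{0,\dots,2^{\lambda-1}-1\}^k$. In coordinate $j$, call
an interval {\em aligned} if it has the form $z+\{0,\dots,2^i-1\}$ with
$0\leq i<\lambda$ and $z\equiv\theta_j\pmod{2^i}$. Two aligned
intervals are nested or disjoint. So the maximal aligned subintervals
of $I_j$ partition $I_j$.

This partition has at most two parts of each length $2^i$. For
$i=\lambda-1$, this holds because $|I_j|\leq2^\lambda$. For smaller
$i$, the aligned intervals of length $2^i$ inside $I_j$ are
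consecutive. Any of them other than the first and the last forms an
aligned interval of length $2^{i+1}$ with one of its two neighbors, and
so it is not maximal.

Taking products, we obtain a random partition of $B$ into sets
$z+Q_e$, with at most $2^k$ sets for each $e$. Let $c(e,z)$ be the
probability that $z+Q_e$ is one of the parts. Then
\[
\sum_{e,z}c(e,z)\,\mathbf 1[u\in z+Q_e]=\mathbf 1[u\in B]
\qquad\mbox{and}\qquad
\sum_{e,z}c(e,z)\leq(2\lambda)^k .
\]
The set $z+Q_e$ can be a part only if
$z_j\equiv\theta_j\pmod{2^{e_j}}$ for all $j$. Hence
$c(e,z)\leq1/|Q_e|$. Define $\psi_B(e,z)=|Q_e|^{1/2}c(e,z)$. Then
$\langle\psi_B,\phi(u)\rangle=\mathbf 1[u\in B]$, and
\[
\|\psi_B\|^2=\sum_{e,z}|Q_e|\,c(e,z)^2\leq\sum_{e,z}c(e,z)
\leq(2\lambda)^k .\qedhere
\]
\end{proof}

\end{document}
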